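\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[On Lipschitz homogeneity]{On Lipschitz homogeneity and the Lipschitz
types of subspaces of a Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Lipschitz version of Banach's homogeneous space problem: a Banach
space which is Lipschitz equivalent to all of its infinite-dimensional
subspaces is isomorphic to $\ell_2$. More generally, we prove that every
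separable space not isomorphic to a Hilbert space has a continuum of subspaces
none of which is Lipschitz equivalent to a Lipschitz retract of another.
Neither reflexivity nor the Radon--Nikod\'ym property is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of nonlinear Banach space theory is to decide which theorems
about linear isomorphisms remain true for bi-Lipschitz maps. Recall that two
Banach spaces are \emph{Lipschitz equivalent} if there is a bijection between
them which is Lipschitz together with its inverse. Banach asked whether a space
isomorphic to all of its infinite-dimensional subspaces must be isomorphic to
$\ell_2$. The answer is positive, by the theorems of Gowers \cite{G} and of
Komorowski and Tomczak-Jaegermann \cite{KT}. The \emph{Lipschitz homogeneous
space problem} is the same question with Lipschitz equivalence in place of
isomorphism. To our knowledge it has remained open. For a survey of homogeneity
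questions see \cite{FR2}.

The usual way to linearize a Lipschitz map is to differentiate it. For
reflexive spaces this turns a Lipschitz equivalence into a pair of complemented
linear embeddings \cite{HM}. In general, however, the derivative takes its
values in the bidual. This is a real obstruction. According to a recent preprint
\cite{O}, there are separable spaces which are Lipschitz equivalent and not
isomorphic. Thus a supply of non-isomorphic subspaces, however large, does not
by itself give even two subspaces of different Lipschitz types.

In the linear category, Godefroy asked how many subspaces a non-Hilbertian
space must have, and Ferenczi and Rosendal \cite{FR1} conjectured that every
separable non-Hilbertian space is \emph{ergodic}, that is, eventual agreement
of binary sequences is Borel reducible to isomorphism of its subspaces. Anisca
\cite{An} proved this for asymptotically Hilbertian spaces, Cuellar Carrera
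\cite{C} for spaces which are not near Hilbert, and de Rancourt and Kurka
\cite{RK} for Orlicz sequence spaces. Cuellar Carrera, de Rancourt and Ferenczi
\cite{CRF} developed dichotomies for non-Hilbertian spaces, one of which we
shall use.

In this paper we solve the Lipschitz homogeneous space problem, and we answer
the Lipschitz form of Godefroy's question as well. Every separable
non-Hilbertian space has a continuum of subspaces none of which is Lipschitz
equivalent to a Lipschitz retract of another. The precise statement,
Theorem~\ref{main}, contains the corresponding linear assertions as special
cases.

Our starting point is an alternative due to Casazza, Dilworth, Kutzarova and
Motakis \cite{CDKM}. They treat separately the blocks of a subsymmetric basis
which have small supremum norm, and they compare the basis with the sequences
formed by consecutive copies of one vector. A failure of domination yields a
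continuum of non-equivalent sequences, whereas domination in the space and in
its dual forces the basis of $\ell_p$ or $c_0$. We carry this idea over to
unconditional bases, where copies of a vector are not available. A vector of
small supremum norm can be cut at random into pieces which behave like copies of
one vector, and we compare the fundamental functions so obtained. Four
functions, none controlled by the others, yield a continuum of Lipschitz types.
Otherwise there is a non-Hilbertian subspace which is asymptotically
Hilbertian. Such subspaces were found in near Hilbert Orlicz spaces in
\cite{RK}.

Section~\ref{s2} contains the main theorem and the first reductions. In
Section~\ref{s3} we overcome the lack of derivatives and reduce the problem to
spaces with an unconditional basis. The two sides of the above alternative are
treated in Sections~\ref{s4} and~\ref{s5}. The last section completes the proof
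and gives the applications.

\section{A continuum of Lipschitz types}\label{s2}

We first fix the terminology. All spaces are real. Subspaces are closed, and
they are infinite-dimensional unless we say otherwise. A space is
\emph{Hilbertian} if it is isomorphic to a Hilbert space, and \emph{near
Hilbert} if it has type $p$ and cotype $q$ for all $p<2<q$. For a
finite-dimensional space $E$, let $d(E)$ be its Banach--Mazur distance to
$\ell_2^{\dim E}$. There are constants $c(m)$ such that
\begin{equation}\label{codim}
d(E)\le c(m)\,d(E_0)\quad\text{if $E_0\subseteq E$ has codimension at most $m$.}
\end{equation}
A space is \emph{asymptotically Hilbertian} if there is $K$ such that, for each
$n$, it has a subspace of finite codimension in which $d(E)\le K$ whenever
$\dim E\le n$. FDD stands for finite-dimensional decomposition, and brackets
denote closed linear spans.

We call $Y$ a \emph{Lipschitz factor} of $Z$, and write $Y\preceq Z$, if there
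are Lipschitz maps $f\colon Y\to Z$ and $g\colon Z\to Y$ with
$g\circ f=\mathrm{id}_Y$. This means that $Y$ is Lipschitz equivalent to a
Lipschitz retract of $Z$. A separable space $X$ is \emph{Lipschitz ergodic} if
there is a map $\alpha\mapsto Y_\alpha$ from $\{0,1\}^\N$ to the subspaces of
$X$, Borel for the Effros structure, such that
\begin{enumerate}[label=(\alph*)]
\item $Y_\alpha$ and $Y_\beta$ are linearly isomorphic if $\alpha_j=\beta_j$ for
all large $j$;
\item $Y_\alpha\not\preceq Y_\beta$ if $\alpha_j\ne\beta_j$ for infinitely many
$j$.
\end{enumerate}
A space with a Lipschitz ergodic subspace is itself Lipschitz ergodic.

\begin{thm}\label{main}
Every separable non-Hilbertian Banach space is Lipschitz ergodic.
\end{thm}

All our families have the form $Y_\alpha=[H_j^{\alpha_j}]_{j\ge1}$, where
$0<\dim H_j^0=\dim H_j^1<\infty$ and each $H_j^{\alpha_j}$ meets the closed span
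of the others only in $0$. Then (a) holds. The map is Borel, since the set of
$\alpha$ for which $Y_\alpha$ meets a given open set is open. So only (b) will
need proof.

The proof of Theorem~\ref{main} is completed in Section~\ref{s6}. It relies on
the following known results. Put $R(E)=E^{**}/E$, and let $R^k$ be the $k$-th
iterate of $R$, with $R^0(E)=E$.

\begin{prop}\label{facts}
Let $X$, $Y$ and $Z$ be separable.
\begin{enumerate}[label=(\arabic*),leftmargin=22pt]
\item\label{fHM} \textup{(\cite{HM}, \cite[Chapter 7]{BL})} If $Y$ Lipschitz
embeds into $Z$, then $Y$ embeds linearly into $Z^{**}$. If $Y\preceq Z$ and $Z$
is reflexive, then $Y$ is isomorphic to a complemented subspace of $Z$.
\item\label{fGK} \textup{(\cite{GK})} If $Y\preceq Z$, then $Y$ is isomorphic to
a complemented subspace of the Lipschitz-free space $\mathcal F(Z)$, which is
separable.
\item\label{fC} \textup{(\cite{C})} If $X$ is not near Hilbert, then it contains
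a minimal system $(z_{i,\epsilon})_{i\in\N,\,\epsilon\in\{0,1\}}$ with the
following property. For $t\in\{0,1\}^\N$ let
$X_t=[z_{i,t(n)}\colon 2^n\le i<2^{n+1},\ n\ge1]$. No separable space contains
complemented copies of $X_t$ for uncountably many $t$.
\item\label{fCRF} \textup{(\cite{CRF})} If $X$ is non-Hilbertian, then it has a
non-Hilbertian subspace which either has an unconditional FDD or contains no
topological direct sum of two non-Hilbertian subspaces.
\item\label{fDJL} \textup{(\cite{DJL})} If $E$ is any Banach space of nontrivial
type, then $R^k(E)=0$ for some $k$.
\end{enumerate}
\end{prop}

For \ref{fGK}, recall that $Y$ is complemented in $\mathcal F(Y)$ by
\cite{GK}, and that $f$ and $g$ linearize to make $\mathcal F(Y)$ complemented
in $\mathcal F(Z)$.

We use Baire category in the manner of \cite{FR1,Ro}. If $\Sigma$ is a finite
alphabet and $\mathcal M\subseteq\Sigma^\N$ is meager, then there are a
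partition of $\N$ into intervals $I_1<I_2<\cdots$ and words
$w_j\in\Sigma^{I_j}$ such that
\begin{equation}\label{meager}
x\notin\mathcal M\quad\text{whenever $x|_{I_j}=w_j$ for infinitely many $j$}
\end{equation}
(see \cite[Section 2.2]{BJ}). This persists if we merge consecutive intervals,
keeping one old word in each new interval and extending it arbitrarily. We take
$\Sigma=\{0,1\}^2$. A Lipschitz map is coded by its values on a dense sequence.
Hence the relations considered below are analytic, and they have the Baire
property.

\begin{lemma}\label{near}
A separable space which is not near Hilbert is Lipschitz ergodic.
\end{lemma}

\begin{proof}
By Proposition~\ref{facts}\,\ref{fGK} and \ref{fC}, for each $s$ there are only
countably many $t$ with $X_t\preceq X_s$. By the Kuratowski--Ulam theorem, the
set $\mathcal M$ of pairs $(t,s)$ with $X_t\preceq X_s$ or $X_s\preceq X_t$ is
meager. Write the words in \eqref{meager} as $w_j=(w_j^0,w_j^1)$, and let
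$t_\alpha$ be the concatenation of the words $w_j^{\alpha_j}$. If $\alpha$ and
$\beta$ differ infinitely often, then $(t_\alpha,t_\beta)$ or
$(t_\beta,t_\alpha)$ lies outside the symmetric set $\mathcal M$. So
$Y_\alpha=X_{t_\alpha}$ satisfies (b).
\end{proof}

\begin{lemma}\label{self}
Suppose that $X$ is separable and not Lipschitz ergodic. Let $(F_n)$ be an FDD
of a subspace of $X$ with $\dim F_n=1$ for odd $n$, and put
$Y_A=[F_n]_{n\in A}$. There are infinite sets $B\subset A$ such that
$A\setminus B$ contains infinitely many even numbers and $Y_A$ Lipschitz embeds
into $Y_B$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of pairs $(A,B)$ such that $Y_A$ Lipschitz embeds
into $Y_B$. Suppose it is meager, and apply \eqref{meager} to
$\mathcal R\cup\mathcal R^{-1}$. The words are pairs of sets
$a_j^0,a_j^1\subseteq I_j$. By merging intervals and adding odd indices we
arrange that $\dim Y_{a_j^0}=\dim Y_{a_j^1}>0$. As in Lemma~\ref{near}, the
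spaces $H_j^\epsilon=Y_{a_j^\epsilon}$ show that $X$ is Lipschitz ergodic,
contrary to the hypothesis.

So $\mathcal R$ is comeager in a basic open set, determined by the first $N$
coordinates. Apply \eqref{meager} to the remaining coordinates, obtaining
intervals $I_j$ of length at least $2$ which partition $(N,\infty)$. Now
$\mathcal R$ is preserved when $A$ is decreased or $B$ is increased. Hence, if
$U$ is any union of infinitely many $I_j$, then $Y_{(N,\infty)\setminus U}$
Lipschitz embeds into $Y_{[1,N]}\oplus Y_U$.

Let $A$, $U_1$ and $U_2$ be the unions of the $I_j$ with $j$ even, $j$ odd and
$j$ divisible by $4$, respectively. Then $Y_A$ Lipschitz embeds into
$Y_{[1,N]}\oplus Y_{U_1}$, and $Y_{U_1}$ into $Y_{[1,N]}\oplus Y_{U_2}$. So $Y_A$
Lipschitz embeds into $\R^m\oplus Y_{U_2}$ for some $m$. Let $B$ consist of
$U_2$ and $m$ odd elements of $A\setminus U_2$.
\end{proof}

The following is the Lipschitz form of Anisca's theorem \cite{An}.

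\begin{cor}\label{ah}
A separable, non-Hilbertian, asymptotically Hilbertian space is Lipschitz
ergodic.
\end{cor}

\begin{proof}
Let $K$ be the constant in the definition. By Mazur's method, choose an FDD
$(F_n)$ of a subspace, with $\dim F_n=1$ for odd $n$, as follows. If
$N_n=\sum_{i<2n}\dim F_i$, then $d(F_{2n})\ge n\,c(N_n)$. Moreover, $d(E)\le K$
for all $E\subseteq[F_i]_{i>2n}$ with $\dim E\le\dim F_{2n}$.

If the space were not Lipschitz ergodic, Lemma~\ref{self} would provide $A$ and
$B$. By Proposition~\ref{facts}\,\ref{fHM} and local reflexivity, there is $C$
such that every finite-dimensional subspace of $Y_A$ is $C$-isomorphic to a
subspace of $Y_B$. Let $2n\in A\setminus B$. A subspace of $F_{2n}$ of
codimension at most $N_n$ then $C$-embeds into $[F_i]_{i>2n}$. So
$d(F_{2n})\le c(N_n)CK$, which is false for large $n$.
\end{proof}

\section{Lipschitz self-embeddings give direct sums}\label{s3}

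In this section we rule out the second alternative of
Proposition~\ref{facts}\,\ref{fCRF}. The model is the spectral argument by
which Gowers and Maurey \cite{GM} showed that a hereditarily indecomposable
space is not isomorphic to a proper subspace. There are two new difficulties.
The approximate eigenspaces have to be non-Hilbertian, and the derivative of a
Lipschitz self-embedding does not map the space into itself.

\begin{thm}\label{sum}
Let $X$ be separable, non-Hilbertian and not Lipschitz ergodic. Then $X$
contains a topological direct sum of two non-Hilbertian subspaces.
\end{thm}

Call an operator $S\colon Y\to W$ \emph{degenerate} if for every $\eps>0$ there
is a finite-dimensional $E\subseteq Y$ with $d(E)>1/\eps$ and $\|S|_E\|<\eps$.
Let $J_Y\colon Y\to Y^{**}$ be the canonical embedding.

\begin{lemma}\label{two}
\begin{enumerate}[label=(\arabic*),leftmargin=22pt]
\item\label{two1} If an operator $T$ on a Banach space is bounded below and is
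not onto, then $T-\mu I$ fails to be bounded below for some $\mu>0$ and for some
$\mu<0$.
\item\label{two2} If $D\colon Y\to Y^{**}$ is an operator and $D-\mu J_Y$ is
degenerate for two values of $\mu$, then $Y$ contains a topological direct sum
of two non-Hilbertian subspaces.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{two1} The real $\mu$ for which $T-\mu I$ is not invertible form a compact
set containing $0$. At its maximum and at its minimum, $T-\mu I$ is a
non-invertible limit of invertible operators, so it is not bounded below. In
particular neither value is $0$.

\ref{two2} Let the values be $\mu_1$ and $\mu_2$, put $S_i=D-\mu_iJ_Y$, and fix
$0<\delta<|\mu_1-\mu_2|/2$. By \eqref{codim}, the spaces $E$ in the definition
of degeneracy can be found in any subspace of finite codimension. So Mazur's
method gives an FDD $(E_n)$ of a subspace $Y_i$, with $d(E_n)\to\infty$ and with
$\|S_i|_{E_n}\|$ decreasing so fast that $\|S_i|_{Y_i}\|\le\delta$. For
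$y_i\in Y_i$,
\begin{align*}
|\mu_1-\mu_2|\,\|y_1\|&\le\|S_2y_1\|+\delta\|y_1\|
\le\|S_2\|\,\|y_1+y_2\|+\delta\|y_2\|+\delta\|y_1\|\\
&\le(\|S_2\|+\delta)\|y_1+y_2\|+2\delta\|y_1\|.
\end{align*}
Thus $Y_1+Y_2$ is a topological direct sum.
\end{proof}

The next lemma will settle the superreflexive case.

\begin{lemma}\label{pi2}
Let $Y$ have an FDD $(F_n)$ with coordinate projections $P_n$, and let
$D\colon Y\to Y$ be an isomorphic embedding. Suppose that $P_{k_n}D=0$ and
$d(F_{k_n})\to\infty$ for some sequence $(k_n)$. Then $D-\mu I$ is degenerate
for some $\mu>0$ and for some $\mu<0$.
\end{lemma}

\begin{proof}
We consider operators $V\colon\ell_2\to Y$ which vanish on all but finitely many
unit vectors $e_i$. Let $\pi_2$ be the $2$-summing norm, and put
$|V|=(\sum_i\|Ve_i\|^2)^{1/2}$. The criterion for factorization through a
Hilbert space \cite[Chapter 2]{P} says that, for finite-dimensional
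$E\subseteq Y$,
\begin{equation}\label{kw}
d(E)=\sup\{\pi_2(V)/|V|\colon V\ne0,\ V(\ell_2)\subseteq E\}.
\end{equation}
Take the sequences $(V_n)$ with $\sup_n\pi_2(V_n)<\infty$ and $|V_n|\to0$, with
the seminorm $\limsup_n\pi_2(V_n)$. Let $\mathcal Z$ be the associated Banach
space. Composition with $D$ defines an operator $T$ on $\mathcal Z$ which is
bounded below. By \eqref{kw}, there are $V_n$ with range in $F_{k_n}$,
$\pi_2(V_n)=1$ and $|V_n|\to0$. Since $P_{k_n}(V_n-DV)=V_n$ for every $V$, the
sequence $(V_n)$ is at positive distance from the range of $T$.

Let $\mu$ be either of the values given by Lemma~\ref{two}\,\ref{two1}, and put
$S=D-\mu I$. For every $0<\eps<1$ there is $V$ with
\begin{equation}\label{appr}
\pi_2(V)=1,\qquad |V|\le\eps^2,\qquad \pi_2(SV)\le\eps^2.
\end{equation}
If $S$ were bounded below on a subspace of finite codimension, we would have
$\|y\|\le C\|Sy\|+\|Qy\|$ for some $C$ and some operator $Q$ into a Euclidean
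space. Then $1\le C\pi_2(SV)+\|Q\|\,|V|$, contradicting \eqref{appr} for small
$\eps$. So every subspace of finite codimension contains subspaces on which
$\|S\|$ is arbitrarily small \cite[Proposition 2.c.4]{LT1}.

Fix $\eps$ and $V$ as in \eqref{appr}, and regard $V$ as defined on $\ell_2^n$.
By Pietsch's domination theorem there is an operator $G$ on $\ell_2^n$, of
Hilbert--Schmidt norm at most $\eps^2$, with $\|SVb\|\le\|Gb\|_2$ for all $b$.
By the previous paragraph and Dvoretzky's theorem there is
$H\colon\ell_2^n\to Y$ such that, for all $b$ and $b'$,
\[
\|b\|_2\le\|Hb\|\le2\|b\|_2,\qquad\|SHb\|\le\eps\|b\|_2,\qquad
\|Vb'\|\le2\|Vb'+Hb\|.
\]
Put $V'=V+\eps^{-1}HG$. Then $\|Vb\|\le2\|V'b\|$, and hence
$\|Gb\|_2\le3\eps\|V'b\|$. Therefore
\[
\|SV'b\|\le2\|Gb\|_2\le6\eps\|V'b\|,\qquad\pi_2(V')\ge\tfrac12,\qquad
|V'|\le3\eps.
\]
The range $E$ of $V'$ satisfies $\|S|_E\|\le6\eps$, and $d(E)\ge1/(6\eps)$ by
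\eqref{kw}.
\end{proof}

For the other case we need two properties of $R$. An operator $S$ induces an
operator $R(S)$, which depends linearly on $S$. The functor $R$ preserves short
exact sequences (see \cite{CG}), and so does the passage to an ultrapower. In
particular, both preserve isomorphic embeddings.

\begin{lemma}\label{ultra}
For any ultraproduct, $\prod_\U R(E_i)$ embeds isomorphically into
$R(\prod_\U E_i)$. Consequently, if $R^k(E_i)\ne0$ for all $i$, then
$R^k(\prod_\U E_i)\ne0$.
\end{lemma}

\begin{proof}
Put $E=\prod_\U E_i$ and $\widetilde E=\prod_\U E_i^{**}$. Let
$L\subseteq\widetilde E$ be finite-dimensional and let
$\Gamma\subseteq\prod_\U E_i^*$ be finite. Local reflexivity, applied in each
coordinate, gives an operator $L\to E$ of norm at most $2$ which is the identity
on $L\cap E$ and preserves the pairing with $\Gamma$. A weak$^*$ cluster point
of these maps is an operator $j\colon\widetilde E\to E^{**}$ which extends $J_E$
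and preserves the pairing with $\prod_\U E_i^*$. The latter space norms
$\widetilde E$, so $\|jx\|\ge\|x\|$. Hence $j$ induces an isomorphic embedding
of $\widetilde E/E=\prod_\U R(E_i)$ into $R(E)$. The second assertion follows by
induction on $k$.
\end{proof}

\begin{lemma}\label{james}
If $S\colon Y\to W$ is an operator and $R(S)$ is not bounded below, then $S$ is
degenerate.
\end{lemma}

\begin{proof}
We adapt James's construction of triangular arrays. Fix $n\in\N$ and
$\delta>0$. Choose $\xi\in Y^{**}$ and $w\in W$ with
$1<\dist(\xi,Y)\le\|\xi\|<2$ and $\|S^{**}\xi-w\|<\delta$. Give $Y\oplus\R$ the
norm
\[
\|(y,t)\|=\max\{\|y\|/2,\ |t|/2,\ \|Sy-tw\|/\delta\}.
\]
Then $(\xi,1)$ has norm less than $1$ in the bidual. For $j=0,\dots,n$ choose
first $f_j\in B_{Y^*}$ vanishing on $y_0,\dots,y_{j-1}$ with $\xi(f_j)=1$. Then,
by Helly's lemma, choose $y_j$ with $\|(y_j,1)\|\le1$ and $f_i(y_j)=1$ for
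$i\le j$.

Put $u_j=y_j-y_0$ and $E=[u_j]_{j=1}^n$. Then $\|u_j\|\le4$ and
$\|Su_j\|\le2\delta$. For $1\le i,j\le n$, the number $f_i(u_j)$ is $1$ if
$i\le j$ and $0$ otherwise. So the functionals biorthogonal to $(u_j)$ have norm
at most $2$, and $\|S|_E\|\le4n\delta$. Also $4d(E)$ is at least the
$\gamma_2$-norm of the triangular matrix, as an operator
$\ell_1^n\to\ell_\infty^n$, and this norm tends to infinity with $n$. Take $n$
large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
By Lemma~\ref{near}, $X$ has nontrivial type. There is a largest $k\ge0$ such
that $R^k(X_\U)\ne0$ for some ultrapower $X_\U$. Otherwise, by
Lemma~\ref{ultra}, an ultraproduct of ultrapowers of $X$ would contradict
Proposition~\ref{facts}\,\ref{fDJL}.

Suppose first that $k=0$, so that $X$ is reflexive. Apply Lemma~\ref{self} to an
FDD with $d(F_{2n})\to\infty$. By Proposition~\ref{facts}\,\ref{fHM} there is a
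linear embedding $D\colon Y_A\to Y_B\subseteq Y_A$. Now Lemma~\ref{pi2} and
Lemma~\ref{two}\,\ref{two2} finish the proof.

Suppose that $k\ge1$. Let $X_m$ be the common kernel of the first $m$ terms of a
norming sequence in $X^*$. As $X_m$ has finite codimension, it has an ultrapower
on which $R^k$ does not vanish. Let $W$ be the ultraproduct of these ultrapowers
along a free ultrafilter on $\N$. Then $R^k(W)\ne0$ by Lemma~\ref{ultra}, and
$W$ is finitely representable in each $X_m$. By compactness of the Banach--Mazur
compacta, $W$ has a finite-dimensional subspace $G_n$ into which all its
subspaces of dimension at most $n$ can be $2$-embedded. By Mazur's method choose
an FDD $(F_n)$ of a subspace of $X$, with $F_{2n}$ $2$-isomorphic to $G_n$ and
$\dim F_{2n-1}=1$.

Take $A$ and $B$ from Lemma~\ref{self}. Put $Y=Y_A$ and $Z=Y_B$, and let
$\iota\colon Z\to Y$ be the inclusion. There is a linear embedding
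$D_0\colon Y\to Z^{**}$. Put $D=\iota^{**}D_0\colon Y\to Y^{**}$.

Let $\U$ be an ultrafilter on the set of finite-dimensional subspaces $i$ of $W$
which contains the order filter. Choose $n(i)\in A\setminus B$ such that $i$
$4$-embeds into $F_{n(i)}$. Then $W$ embeds into $G=\prod_\U F_{n(i)}$, so
$R^k(G)\ne0$. The coordinate projections $P_{n(i)}$ induce a projection $P$ of
$Y_\U$ onto $G$ which vanishes on $Z_\U$.

Consider the exact functor $\Phi(E)=R^k(E_\U)$. By Lemma~\ref{ultra},
$\Phi(R(Y))$ embeds into $R^{k+1}(Y_\U)$, which is $0$ by the maximality of $k$.
Hence $\Phi(J_Y)$ is an isomorphism of $\Phi(Y)$ \emph{onto} $\Phi(Y^{**})$. The
same holds for $Z$. Since $\iota^{**}J_Z=J_Y\iota$, we obtain an operator
\[
T=\Phi(J_Y)^{-1}\Phi(D)=\Phi(\iota)\Phi(J_Z)^{-1}\Phi(D_0)
\]
on $\Phi(Y)$. It is bounded below. It is not onto, because $R^k(P)\ne0$ and
$R^k(P)\Phi(\iota)=0$.

Let $\mu$ be either of the values given by Lemma~\ref{two}\,\ref{two1}, and put
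$S=D-\mu J_Y$. Then $\Phi(S)=\Phi(J_Y)(T-\mu I)$ is not bounded below. As $R$
preserves embeddings, $R(S_\U)$ is not bounded below either. By
Lemma~\ref{james}, $S_\U$ is degenerate. Degeneracy is witnessed by
finite-dimensional subspaces, so $S$ is degenerate too. It remains to apply
Lemma~\ref{two}\,\ref{two2}.
\end{proof}

\begin{cor}\label{unc}
Let $X$ be separable, non-Hilbertian and not Lipschitz ergodic. Then $X$ has a
non-Hilbertian subspace with an unconditional basis.
\end{cor}

\begin{proof}
Theorem~\ref{sum} applies to every non-Hilbertian subspace of $X$. So
Proposition~\ref{facts}\,\ref{fCRF} gives a non-Hilbertian subspace $Y$ with an
unconditional FDD $(E_n)$. We are done unless every normalized sequence
$(x_n)$ with $x_n\in E_n$ is equivalent to the unit vector basis of $\ell_2$. In
that case the closed graph theorem lets us assume that
$Y=(\sum E_n)_{\ell_2}$.

By Corollary~\ref{ah}, $Y$ is not asymptotically Hilbertian. Fix $K$. For some
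$n$, every tail of $Y$ contains a finitely supported $n$-dimensional subspace
$E$ with $d(E)>K^2$. By compactness, there is $G$ with $d(G)\ge K^2$ such that
every tail contains finitely supported $2$-isomorphic copies of $\ell_2^m(G)$
for all $m$. By Kwapie\'n's theorem \cite[Chapter 3]{P}, the type $2$ constant
or the cotype $2$ constant of $G$ is at least $K$. So for suitable
$x_1,\dots,x_N\in G$, the $1$-unconditional sequence $(r_ix_i)$ in
$L_2(\{-1,1\}^N;G)$ spans a space $E$ with $d(E)\ge K/2$. Here the $r_i$ are the
Rademacher functions. Place copies of these sequences successively in $Y$, for
$K=1,2,\dots$. Their union is the required basic sequence.
\end{proof}

\section{Spaces with independent quadruples}\label{s4}

In this section and the next, $X$ is a near Hilbert space with a normalized
$1$-unconditional basis $(e_n)$. By James's theorem, $X$ is reflexive. We give
here a criterion for $X$ to be Lipschitz ergodic. As in \cite{KT}, we use
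subspaces with a two-dimensional unconditional decomposition, on which several
lattice norms are imposed at once. We distinguish them by a cross-ratio, as in
the classification of quadruples of subspaces \cite{GP}.

Let $\Omega$ be a finite set, and let $x_{l,\omega}$ ($1\le l\le4$,
$\omega\in\Omega$) be non-zero vectors with finite, pairwise disjoint supports.
Write $x_l(S)=\sum_{\omega\in S}x_{l,\omega}$. We call this family a
\emph{$K$-independent quadruple} if, whenever $\Omega=S_1\cup\dots\cup S_4$,
there are $j$ and $S\subseteq S_j$ with
\begin{equation}\label{indep}
\|x_j(S)\|>K\|x_l(S)\|\qquad\text{for all }l\ne j.
\end{equation}

\begin{thm}\label{quad}
If every tail $[e_n]_{n\ge N}$ contains $K$-independent quadruples for all $K$,
then $X$ is Lipschitz ergodic.
\end{thm}

For an integer $\tau\ge3$, let $\lambda^\tau_1,\dots,\lambda^\tau_4$ be the
functionals $v_1$, $v_2$, $v_1-v_2$, $v_1-\tau v_2$ on $\R^2$. Their kernels are
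spanned by the vectors $u_1=(0,1)$, $u_2=(1,0)$, $u_3=(1,1)$, $u_4=(\tau,1)$,
whose cross-ratio is
\[
\frac{\det(u_1,u_4)\det(u_2,u_3)}{\det(u_1,u_3)\det(u_2,u_4)}=\tau.
\]

\begin{lemma}\label{cross}
For each $\tau$ there is $\Delta$ with the following property. If $\sigma\ge3$
is an integer different from $\tau$ and $U$ is a $2\times2$ matrix, then there
is $j$ such that
\[
|\lambda_l^\sigma(Uv)|\le\Delta\|v\|_2\,|\lambda_l^\sigma(Uu_j)|
\qquad(v\in\R^2,\ 1\le l\le4).
\]
\end{lemma}

\begin{proof}
Otherwise there are $\sigma_n$, $U_n$ and indices $l_n(j)$ such that, for each
$j$, the functional $\lambda^{\sigma_n}_{l_n(j)}\circ U_n$ is non-zero and its
kernel tends to $\R u_j$. For large $n$ these four kernels are distinct. Hence
$U_n$ is invertible and $l_n$ is a permutation. The cross-ratio of the kernels
is then one of
\[
\sigma_n,\quad\frac1{\sigma_n},\quad1-\sigma_n,\quad\frac1{1-\sigma_n},\quad
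\frac{\sigma_n}{\sigma_n-1},\quad\frac{\sigma_n-1}{\sigma_n}.
\]
It must tend to $\tau$. But $|\sigma_n-\tau|\ge1$, and the other five numbers
are at most $3/2$.
\end{proof}

Given a quadruple and $\tau$, put
$v\otimes\omega=\sum_l\lambda_l^\tau(v)x_{l,\omega}$ for $v\in\R^2$. The planes
$\R^2\otimes\omega$ are disjointly supported. We call them \emph{fibres with
parameter $\tau$}, and we denote their span by $Z^\tau$.

\begin{lemma}\label{factor}
For each $\tau$ there is a constant $C(\tau)$, depending only on $\tau$ and $X$,
with the following property. Let $Z^\tau$ be built on a $K$-independent
quadruple. Let $Y$ be the closed span of disjointly supported fibres
$\R^2\otimes\gamma$, whose parameters all differ from $\tau$. If
$U\colon Z^\tau\to Y$ and $V\colon Y\to Z^\tau$ are operators with $VU=I$, then
$K\le C(\tau)\|U\|\|V\|$.
\end{lemma}

\begin{proof}
Write $\lambda_l=\lambda_l^\tau$ and $M=\|U\|\|V\|$. The letter $C$ denotes
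constants which depend only on $\tau$ and $X$. Define matrices
$U_{\gamma\omega}$ by
$U(v\otimes\omega)=\sum_\gamma(U_{\gamma\omega}v)\otimes\gamma$. For each
$\omega$, split the indices $\gamma$ into four classes, according to a value of
$j$ that Lemma~\ref{cross} gives for $U_{\gamma\omega}$. Let $y_{i,\omega}(v)$
be the part of $U(v\otimes\omega)$ in the $i$-th class. Coordinatewise in $X$,
\begin{equation}\label{dom}
|y_{i,\omega}(v)|\le|U(v\otimes\omega)|,\qquad
|y_{i,\omega}(v)|\le\Delta\|v\|_2\,|U(u_i\otimes\omega)|.
\end{equation}
Define $T_{i,\omega}$ by letting $(T_{i,\omega}v)\otimes\omega$ be the component
of $Vy_{i,\omega}(v)$ in the fibre $\omega$. Then $\sum_iT_{i,\omega}=I$.

Let $(\epsilon_\omega)$ be independent random signs, and let $M_\epsilon$ be the
isometry of $Z^\tau$ which multiplies the fibre $\omega$ by $\epsilon_\omega$.
For $S\subseteq\Omega$,
\[
\sum_{\omega\in S}(T_{i,\omega}v)\otimes\omega
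=\E\,M_\epsilon V\sum_{\omega\in S}\epsilon_\omega y_{i,\omega}(v).
\]
Since $X$ has finite cotype, Rademacher averages in $X$ are equivalent to norms
of square functions \cite[Theorem 1.d.6]{LT2}. Writing
$v\otimes S=\sum_{\omega\in S}v\otimes\omega$, we deduce from \eqref{dom} that
\begin{equation}\label{diag}
\Big\|\sum_{\omega\in S}(T_{i,\omega}v)\otimes\omega\Big\|
\le CM\min\{\|v\otimes S\|,\ \|v\|_2\|u_i\otimes S\|\}.
\end{equation}

Put
\[
q_j(\omega)=\sum_{i=1}^4|\lambda_j(T_{i,\omega}u_j)|
+|\lambda_j(T_{j,\omega}u_1)|+|\lambda_j(T_{j,\omega}u_2)|.
\]
The expression $\sum_jq_j$ is a norm on quadruples $(T_1,\dots,T_4)$ of
matrices. Indeed, if it vanishes, then each $T_i$ preserves four distinct lines
and so is scalar, and $\lambda_i\circ T_i=0$ gives $T_i=0$. As
$\sum_iT_{i,\omega}=I$, there is $\eta=\eta(\tau)>0$ such that the sets
$S_j=\{\omega\colon q_j(\omega)\ge\eta\}$ cover $\Omega$.

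Take $j$ and $S\subseteq S_j$ as in \eqref{indep}. Since $\lambda_j(u_j)=0$, we
have $\|u_j\otimes S\|\le CK^{-1}\|x_j(S)\|$. Apply \eqref{diag} to each of the
six terms of $q_j$, keeping only the components along the vectors
$x_{j,\omega}$. This gives
\[
\eta\|x_j(S)\|\le\Big\|\sum_{\omega\in S}q_j(\omega)x_{j,\omega}\Big\|
\le CM\|u_j\otimes S\|\le CMK^{-1}\|x_j(S)\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Choose quadruples with successive supports, the $j$-th being $K_j$-independent
with $K_j\ge j\max\{C(2j+1),C(2j+2)\}$. For $\epsilon\in\{0,1\}$, let
$H_j^\epsilon$ be the space $Z^{2j+1+\epsilon}$ built on the $j$-th quadruple.
Put $Y_\alpha=[H_j^{\alpha_j}]_j$.

Suppose that $Y_\alpha\preceq Y_\beta$. By
Proposition~\ref{facts}\,\ref{fHM}, the identity of $Y_\alpha$ factors linearly
through $Y_\beta$, with some constant $M$. The space $H_j^{\alpha_j}$ is
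$1$-complemented in $Y_\alpha$. If $\alpha_j\ne\beta_j$, its parameter does not
occur in $Y_\beta$, and Lemma~\ref{factor} gives $j\le M$. This proves (b).
\end{proof}

\section{Spaces without independent quadruples}\label{s5}

We now turn to the other side of the alternative, where vectors of small
supremum norm take the place of the sequences generated by one vector in
\cite{CDKM}.

\begin{thm}\label{flat}
Suppose that $X$ is non-Hilbertian and that, for some $K\geq1$, it contains no
$K$-independent quadruple. Then $X$ has a non-Hilbertian, asymptotically
Hilbertian subspace.
\end{thm}

We keep these hypotheses throughout the section. Since $X$ is near Hilbert, for
each $\delta>0$ there is $C_\delta$ such that disjoint vectors $w_1,\dots,w_N$
satisfy
\begin{equation}\label{est}
C_\delta^{-1}N^{1/2-\delta}\min_i\|w_i\|\le\Big\|\sum_iw_i\Big\|
\le C_\delta N^{1/2+\delta}\max_i\|w_i\|.
\end{equation}
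An \emph{$\ell_2^L$-system} is a family of $L$ disjoint, normalized, finitely
supported vectors $w_r$ with
$\frac12\|a\|_2\le\|\sum a_rw_r\|\le2\|a\|_2$ for all $a$. By the finite form of
Krivine's theorem \cite{K,R} and \eqref{est}, for each $L$ there is $N(L)$ such
that the span of any $N(L)$ basis vectors contains an $\ell_2^L$-system.

The vectors below come with an \emph{expansion} $z=\sum_\nu a_\nu u_\nu$, a
finite sum in which the $u_\nu$ are disjoint, normalized and finitely supported.
Relative to this expansion, put
\[
\|z\|_\infty=\max_\nu|a_\nu|,\qquad
\varphi_z(s)=\E\Big\|\sum_\nu\xi_\nu a_\nu u_\nu\Big\|\quad(0<s\le1),
\]
where the $\xi_\nu$ are independent, $\{0,1\}$-valued and of mean $s$. The
function $\varphi_z$ is non-decreasing, and
$s\|z\|\le\varphi_z(s)\le\varphi_z(1)=\|z\|$. The use of concentration to
produce almost symmetric sequences goes back to \cite{AM}. We need only a
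variance estimate.

\begin{lemma}\label{var}
$\Var\|\sum_\nu\xi_\nu a_\nu u_\nu\|\le\|z\|_\infty\|z\|$.
\end{lemma}

\begin{proof}
Let $f$ be this random norm, and let $f_\nu$ be its value when $\xi_\nu$ is
replaced by an independent copy. If $z^*$ is a norming functional for
$\sum\xi_\nu a_\nu u_\nu$, then $f-f_\nu\le|z^*(a_\nu u_\nu)|$. Hence
$\sum_\nu(f-f_\nu)_+^2\le\|z\|_\infty\|z\|$ by unconditionality. Apply the
Efron--Stein inequality \cite[Theorem 3.1]{BLM}.
\end{proof}

Suppose that $\|z_n\|=1$ and $\|z_n\|_\infty\to0$, and that
$g(t)=\lim_n\log_2(2^{t/2}\varphi_{z_n}(2^{-t}))$ exists for all integers
$t\ge0$. For each integer $s\ge0$, we call the function $h(t)=g(s+t)-g(s)$ a
\emph{profile}. If $h$ is a profile, then so is $h(s+\cdot)-h(s)$. The next
lemma shows that a profile measures how far a certain fundamental function is
from that of $\ell_2$.

\begin{lemma}\label{real}
Let $h$ be a profile and $T\in\N$. Every tail of $X$ contains disjoint, finitely
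supported vectors $w_1,\dots,w_{2^T}$ such that
\[
\tfrac12\,2^{h(t)-t/2}\le\Big\|\sum_{i\in S}w_i\Big\|\le2\cdot2^{h(t)-t/2}
\qquad(|S|=2^{T-t},\ 0\le t\le T).
\]
\end{lemma}

\begin{proof}
Independently, give each term of the expansion of $z_n$ the label $i$ with
probability $2^{-s-T}$ for $1\le i\le2^T$, and discard it otherwise. By
Lemma~\ref{var}, if $|S|=2^{T-t}$, the norm of the part labelled in $S$ tends in
probability to $2^{g(s+t)-(s+t)/2}$. Deleting the terms whose supports meet
$[1,N]$ changes each norm by at most $N\|z_n\|_\infty$. Take $n$ large and a
suitable outcome, and multiply the labelled parts by $2^{s/2-g(s)}$.
\end{proof}

Let $\theta(t)$ be the supremum of $|h(t')|$ over all profiles $h$ and all
$t'\le t$. By Lemma~\ref{real} and \eqref{est}, $\theta(t)$ is finite and
$\theta(t)/t\to0$.

\begin{lemma}\label{bdd}
The bounded profiles are uniformly bounded.
\end{lemma}

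\begin{proof}
Fix $\rho$ with $2^{\rho-6}>K$. We claim that there are no profiles $h_l$,
integers $t_l\ge0$ and real numbers $c_l$ ($1\le l\le4$) such that
\begin{equation}\label{pattern}
h_j(t_j)+c_j\ge h_l(t_j)+c_l+\rho\qquad\text{whenever }l\ne j.
\end{equation}
Suppose there are. Put $T=2+\max t_j$ and $\Omega=\{1,\dots,2^T\}$. Apply
Lemma~\ref{real} to the four profiles, with successive supports, and multiply
the $l$-th family by $2^{c_l}$ to obtain $(x_{l,\omega})$. If
$\Omega=S_1\cup\dots\cup S_4$, some $S_j$ contains a set $S$ of size
$2^{T-t_j-2}$. Take $S'\supseteq S$ of size $2^{T-t_j}$. It is a union of four
sets of size $|S|$, so $\|x_j(S')\|\le16\|x_j(S)\|$. Hence
\[
\|x_j(S)\|\ge2^{-5}\,2^{c_j+h_j(t_j)-t_j/2},\qquad
\|x_l(S)\|\le2\cdot2^{c_l+h_l(t_j)-t_j/2}.
\]
So the quadruple is $K$-independent. This contradiction proves the claim.

Suppose that bounded profiles take arbitrarily large values. Start with any
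bounded profile $h_1$ and $t_1=c_1=0$. At step $l$, first choose $c_l$ such that
$c_l+\theta(t_j)+\rho\le h_j(t_j)+c_j$ for all $j<l$. Then choose a bounded
profile $h_l$ and $t_l$ such that $h_l(t_l)+c_l\ge\sup h_j+c_j+\rho$ for all
$j<l$. This gives \eqref{pattern}. So there is $C\ge0$ such that $h\le C$ for
all bounded profiles. By shifting, they also satisfy
\begin{equation}\label{mono}
h(t')\le h(t)+C\qquad(t'\ge t).
\end{equation}

Suppose now that bounded profiles take arbitrarily negative values. Given
$m\ge1$ and a bounded profile $h$, let $s$ minimize $h(s)+s/m$. Then
$s/m\le-h(s)\le\theta(s)$, so $s\le s_m$ for some $s_m$ independent of $h$. The
profile $h(s+\cdot)-h(s)$ is at least $-1$ on $[0,m]$, and its infimum is at
most $\inf h+\theta(s_m)$.

Put $\sigma=\rho+C+1$ and $t_1=0$. By the previous paragraph we can successively
choose bounded profiles $h_l$ and integers $t_{l+1}>t_l$ such that $h_l\ge-1$ on
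$[0,t_l]$ and $h_l(t_{l+1})\le-5\sigma$. Put $c_l=-l\sigma$. Then
$h_j(t_j)+c_j\ge-1-j\sigma$. For $l>j$ we have
$h_l(t_j)+c_l\le C-(j+1)\sigma$. For $l<j$, \eqref{mono} gives
$h_l(t_j)+c_l\le C-6\sigma$. Again \eqref{pattern} holds, which is impossible.
\end{proof}

Call $z$ \emph{$(C,m)$-regular} if $\|z\|_\infty\le2^{-m}\|z\|$ and
\[
C^{-1}\sqrt s\,\|z\|\le\varphi_z(s)\le C\sqrt s\,\|z\|\qquad(2^{-m}\le s\le1).
\]
The sum of two disjoint $(C,m)$-regular vectors is $(2C,m)$-regular. The
following corollary allows us to recover the factor lost in such a sum.

\begin{cor}\label{improve}
There is $C_0\geq1$ such that, for all $C$ and $m$, there is $M>m$ for which
every $(C,M)$-regular vector is $(C_0,m)$-regular.
\end{cor}

\begin{proof}
Let $C'\geq0$ be a bound given by Lemma~\ref{bdd}, and put $C_0=2^{C'+2}$. If no
$M$ works, choose normalized counterexamples $z_M$. A subsequence defines a
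profile $g$ with $|g|\le\log_2C$, and so $|g|\le C'$. For large $M$ in this
subsequence, the required estimate holds at $s=1,\frac12,\dots,2^{-m}$ with
constant $2^{C'+1}$. Since $\varphi_{z_M}$ is monotone, $z_M$ is
$(C_0,m)$-regular, a contradiction.
\end{proof}

\begin{lemma}\label{pieces}
Let $Q\ge1$ and $m\in\N$. Every tail of $X$ contains a space $E$ with
$d(E)\ge Q/3$, spanned by finitely many disjoint vectors with given expansions,
all of whose elements are $(C_0,m)$-regular.
\end{lemma}

\begin{proof}
By Corollary~\ref{improve}, it suffices to obtain $(C,M)$-regularity for an
arbitrary $M$, with $C$ independent of $M$. Fix an integer $L\ge16Q^24^M$. We
first find disjoint vectors $y_1,\dots,y_n$ in the tail such that
\begin{enumerate}[label=(\roman*)]
\item $\|y_i\|_\infty\le2^{-M-1}$;
\item $\varphi_{\sum b_iy_i}(s)\le C'\sqrt s\,\|b\|_2$ for all $b$ and $s$,
where $C'$ is independent of $M$;
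\item either all $\|y_i\|\le1$ and $\|\sum b_iy_i\|\ge Q\|b\|_2$ for some
$b\ne0$, or all $\|y_i\|\ge Q$ and $\|\sum b_iy_i\|\le\|b\|_2$ for some $b\ne0$.
\end{enumerate}

Suppose that $X$ fails an upper $2$-estimate for disjoint vectors. Then the tail
contains disjoint, normalized, finitely supported vectors $u_1,\dots,u_n$ with
$\Lambda=\max_{\|b\|_2=1}\|\sum b_iu_i\|\ge2^{M+1}Q$. Put $y_i=(Q/\Lambda)u_i$.
Then (i) and (iii) are clear, and (ii) holds with $C'=Q$ by Jensen's inequality.

Suppose that $X$ has an upper $2$-estimate with constant $C''$. Since $X$ is
non-Hilbertian, the tail contains finitely supported vectors $x=\sum a_ke_k$
with $\|x\|\le1$ and $\|a\|_2$ arbitrarily large. We may assume that the non-zero
$a_k$ belong to $\{1,\frac12,\frac14,\dots\}$. Divide each of the corresponding
level sets into sets of size $N=N(L)$ and a remainder of size less than $N$. Let
$A_1,\dots,A_n$ be all the sets of size $N$, and let $b_i$ be the value of $a$
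on $A_i$. Then $\|a\|_2^2\le N\|b\|_2^2+2N$, so we may assume that
$\|b\|_2\ge4Q$. Take an $\ell_2^L$-system $(u_{i,r})_r$ supported on $A_i$, and
put $y_i=2QL^{-1/2}\sum_ru_{i,r}$. Then $Q\le\|y_i\|\le4Q$. Coordinatewise
$|\sum b_iy_i|\le4Q|x|$, so (iii) holds. The choice of $L$ gives (i), and
Jensen's inequality gives (ii) with $C'=2QC''$.

Now take an $\ell_2^{nL}$-system $(w_{i,r})$ supported after the $y_i$. Put
$w_i=L^{-1/2}\sum_{r\le L}w_{i,r}$ and $E=[y_i+w_i]_{i\le n}$. By (iii),
unconditionality and the parallelogram law, $d(E)\ge Q/3$.

Let $z=\sum b_i(y_i+w_i)\ne0$ and $2^{-M}\le s\le1$. The random variable
$\zeta=L^{-1}\sum_{i,r}b_i^2\xi_{i,r}$ has mean $s\|b\|_2^2$ and variance at
most $s\|b\|_2^4/L$. Since $sL\ge8$, Chebyshev's inequality shows that $\zeta$
is at least half its mean with probability at least $\frac12$. So
$\frac13\sqrt s\,\|b\|_2\le\E\sqrt\zeta\le\sqrt s\,\|b\|_2$. Together with (ii)
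this yields
\[
\tfrac16\sqrt s\,\|b\|_2\le\varphi_z(s)\le(C'+2)\sqrt s\,\|b\|_2.
\]
Also $\|z\|_\infty\le2^{-M-1}\|b\|_2\le2^{-M}\|z\|$. Comparing with $s=1$, we
see that $z$ is $(6(C'+2),M)$-regular.
\end{proof}

\begin{lemma}\label{grid}
Put $Q=17C_0^2K$. For each $n$ there is $m$ with the following property. If
$x_1,\dots,x_n$ are disjoint normalized vectors, all of whose linear
combinations are $(C_0,m)$-regular, then
\[
(Q+1)^{-1}\|b\|_2\le\Big\|\sum b_ix_i\Big\|\le(Q+1)\|b\|_2\qquad(b\in\R^n).
\]
\end{lemma}

\begin{proof}
If the upper estimate fails, let $b_i=|f(x_i)|$ for a functional $f$ of norm one
such that $\|b\|_2>Q+1$. If the lower estimate fails, choose $b\ge0$ with
$\|\sum b_ix_i\|=1$ and $\|b\|_2>Q+1$. In both cases $b_i\le1$. Restrict $b$ to
the set $\Lambda=\{i\colon b_i\ge n^{-1/2}\}$, so that still $\|b\|_2\ge Q$. The
numbers $\mu_i=b_i^2/\|b\|_2^2\ge n^{-2}$ define a probability $\mu$ on
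$\Lambda$, with powers $\mu^3$ and $\mu^4$. For $I\subseteq\Lambda$ put
$z_I=\sum_{i\in I}\sqrt{\mu_i}\,x_i$. In the first case $\|z_I\|\ge Q\mu(I)$,
and in the second case $\|z_I\|\le1/Q$.

Independently, give each term of the expansion of $z_\Lambda$ a label
$(l,r)\in\{1,2,3,4\}\times\Lambda^3$, with probability $\mu^3(r)/4$. Let
$w_{i,l,r}$ be the part of $z_{\{i\}}$ with label $(l,r)$. These probabilities
are at least $n^{-6}/4$. So if $m$ is large in terms of $n$, regularity and
Lemma~\ref{var} give an outcome for which
\begin{equation}\label{conc}
\frac{\sqrt{\mu^3(J)}}{4C_0}\,\|z_I\|
\le\Big\|\sum_{i\in I,\,r\in J}w_{i,l,r}\Big\|
\le C_0\sqrt{\mu^3(J)}\,\|z_I\|
\end{equation}
for all $l$, all $I\subseteq\Lambda$ and all $J\subseteq\Lambda^3$. For
$\omega\in\Omega=\Lambda^4$, let $\omega^{(l)}\in\Lambda^3$ be obtained by
deleting the $l$-th coordinate. Put
$x_{l,\omega}=w_{\omega_l,\,l,\,\omega^{(l)}}$. We show that this quadruple is
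$K$-independent, which is a contradiction.

Let $\Omega=S_1\cup\dots\cup S_4$, and choose $j$ with $\mu^4(S_j)\ge\frac14$.
In the first case, Fubini's theorem gives $r$ and $I$ with $\mu(I)\ge\frac14$
such that $S=\{\omega\colon\omega_j\in I,\ \omega^{(j)}=r\}$ is contained in
$S_j$. For $l\ne j$ the coordinate $\omega_l$ is constant on $S$. So
\eqref{conc} gives
\[
\|x_j(S)\|\ge\frac{Q\sqrt{\mu^3(r)}}{16C_0},\qquad
\|x_l(S)\|\le C_0\sqrt{\mu^4(S)}\le C_0\sqrt{\mu^3(r)}.
\]
In the second case there are $i$ and $J$ with $\mu^3(J)\ge\frac14$ such that
$S=\{\omega\colon\omega_j=i,\ \omega^{(j)}\in J\}$ is contained in $S_j$. For
$l\ne j$, \eqref{conc} gives
\[
\|x_j(S)\|\ge\frac{\sqrt{\mu_i}}{8C_0},\qquad
\|x_l(S)\|\le\|x_l(\{\omega\colon\omega_j=i\})\|\le\frac{C_0\sqrt{\mu_i}}{Q}.
\]
In both cases \eqref{indep} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Put $m_1=1$, and let $m_{k+1}$ be given by Corollary~\ref{improve} for $2C_0$
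and $m_k$. By Lemma~\ref{pieces}, choose spaces $E_k$ with successive supports
such that $d(E_k)\ge k$ and all elements of $E_k$ are $(C_0,m_{k+1})$-regular.
The space $Y=[E_k]_{k\ge1}$ is non-Hilbertian. The disjoint vectors spanning the
$E_k$ form a $1$-unconditional basis of $Y$.

Every $z\in E_k+\dots+E_N$ is $(C_0,m_k)$-regular. This follows by downward
induction on $k$. Indeed, $z$ is the sum of two disjoint
$(C_0,m_{k+1})$-regular vectors, one in $E_k$ and one in $E_{k+1}+\dots+E_N$. So
it is $(2C_0,m_{k+1})$-regular, and hence $(C_0,m_k)$-regular.

Fix $n$, and choose $k$ so large that Lemma~\ref{grid} applies with $m=m_k$ to
families of at most $(8n^2+1)^n$ vectors. Let $G$ be a finitely supported
subspace of $[E_i]_{i\ge k}$ of dimension at most $n$, with Auerbach basis
$(g_j)$. Working coordinatewise in the basis of $Y$, put $g=\sum|g_j|$. Divide
the support of $g$ into at most $(8n^2+1)^n$ sets, on each of which every ratio
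$g_j/g$ oscillates by at most $1/(4n^2)$. The restrictions of $g$ to these sets
are disjoint, and each $g_j$ is within $1/(4n)$ of their span. By
Lemma~\ref{grid} and a small perturbation, $d(G)\le2(Q+1)^2$. Approximation
extends this bound to all subspaces of $[E_i]_{i\ge k}$ of dimension at most
$n$. So $Y$ is asymptotically Hilbertian.
\end{proof}

\section{Applications to Lipschitz homogeneity}\label{s6}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is separable, non-Hilbertian and not Lipschitz ergodic. Then no
subspace of $X$ is Lipschitz ergodic. By Lemma~\ref{near} and
Corollary~\ref{unc}, we may assume that $X$ is near Hilbert and has a normalized
$1$-unconditional basis. By Theorem~\ref{quad}, after deleting finitely many
basis vectors, there is $K$ for which $X$ has no $K$-independent quadruple.
Theorem~\ref{flat} then gives a non-Hilbertian, asymptotically Hilbertian
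subspace. This contradicts Corollary~\ref{ah}.
\end{proof}

\begin{cor}\label{count}
Every separable non-Hilbertian Banach space has a continuum of subspaces none of
which is Lipschitz equivalent to a Lipschitz retract of another. Moreover, its
subspaces cannot be classified up to Lipschitz equivalence by a Borel assignment
of real numbers.
\end{cor}

\begin{proof}
The relation of eventual agreement on $\{0,1\}^\N$ has a continuum of classes.
By the zero-one law, it has no complete Borel invariant with real values. Now
apply Theorem~\ref{main}.
\end{proof}

\begin{cor}\label{hom}
An infinite-dimensional Banach space which is Lipschitz equivalent to all of its
infinite-dimensional subspaces is isomorphic to $\ell_2$.
\end{cor}

\begin{proof}
The space is Lipschitz equivalent to a separable subspace, so it is separable.
All of its subspaces are Lipschitz equivalent to each other. By
Corollary~\ref{count}, it is Hilbertian.
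\end{proof}

\begin{rem}
The proof of Theorem~\ref{sum} needs a single operator from the space into its
bidual, and a uniform homeomorphism does not provide one. We do not know whether
Corollary~\ref{hom} holds for uniform homeomorphisms.
\end{rem}

\end{document}
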